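\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\Sy}{\mathbb S}
\newcommand{\E}{\mathbf E}
\newcommand{\bP}{\mathbf P}
\newcommand{\bQ}{\mathbf Q}
\newcommand{\Id}{\mathrm{Id}}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title{\bf Asymptotic Equivalence for Nonparametric Diffusion Coefficients}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
A diffusion in $\R^d$ is observed at the times $i/n$ in $[0,1]$. Its diffusion matrix $a(t,x)$ and its drift are unknown. We prove that this experiment is globally asymptotically equivalent, in Le Cam's sense, to observing a variance-stabilized signal $\Gamma(a)$ in Gaussian white noise along a random path, provided that $a$ has parabolic H\"older smoothness $\beta>1$. The threshold is the same in every dimension and cannot be lowered. For $1<\beta\le2$ the best attainable distance is $n^{-(\beta-1)/(2\beta+2)+o(1)}$. Locally, and for a known drift, the path can be taken ancillary, which gives a nonparametric form of local asymptotic mixed normality. The main tool is a Hungarian construction for stochastic integrals. It replaces one Gaussian random walk by two independent Brownian motions, one for its path and one for its squared increments.
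\end{abstract}

\section{Introduction}

Two sequences of experiments are asymptotically equivalent if their Le Cam distance $\Delta$ tends to zero. Every decision problem with bounded loss then has the same asymptotic solution in both. Brown and Low \cite{BL} and Nussbaum \cite{Nu} showed that Gaussian regression and density estimation are equivalent to a signal in white noise. Grama and Nussbaum \cite{GN} did the same for regression in an exponential family. In particular, independent observations $N(0,g(i/n))$ are equivalent to the signal $2^{-1/2}\log g$ in white noise, if $g$ has H\"older exponent above $1/2$.

In point [C] of their introduction, Grama and Nussbaum offer this example as a pilot for a harder model: a discretely observed diffusion whose coefficient is an unknown function of time and of the state. Our purpose is to treat that model, in any dimension. We observe $X_{i/n}$, $i=1,\dots,n$, where
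\begin{equation}\label{X}
dX_t=b(t,X_t)\,dt+a(t,X_t)^{1/2}dW_t,\qquad X_0=x_0\in\R^d,
\end{equation}
and both $a$ and $b$ are unknown. The accompanying experiment is the continuous observation of
\begin{equation}\label{G}
\begin{aligned}
dZ_t&=\Gamma\big(a(t,Y_t)\big)\,dt+n^{-1/2}dB_t, & Z_0&=0,\\
dY_t&=b(t,Y_t)\,dt+V_t^{1/2}dW_t, & Y_0&=x_0,
\end{aligned}
\qquad t\in[0,1].
\end{equation}
Here $B$ and $W$ are independent Brownian motions, and $\Gamma$ stabilizes the variance in the family $N(0,A)$. For $d=1$ it is $2^{-1/2}\log$. The matrix $V_t$ is a \emph{known} function of the past observations, which we call the design. Thus $a$ enters the likelihood only as a signal in homoscedastic white noise.

The region that $X$ explores depends on $a$, so the design has to imitate $a$. It does not matter how this is done. We prove equivalence for every design that tracks $a(t,Y_t)$ with an error polynomially smaller than $n^{-1/(2\beta+2)}$. Two choices are of special interest.
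\begin{description}
\item[{[1] Local case:}] $V_t=a_0(t,Y_t)$, for $a$ near a given $a_0$. If the drift is known, $Y$ is ancillary and (\ref{G}) is exactly mixed normal.
\item[{[2] Global case:}] $V_t$ is obtained by averaging $dZ$ over the last $n^{-1/2}$ units of time. For $d=1$ this is, apart from truncation and the start of the interval,
\[
2^{-1/2}\log V_t=\sqrt n\,\big(Z_t-Z_{t-n^{-1/2}}\big).
\]
\end{description}

The relation to earlier work is as follows.
\begin{description}
\item[{[A]}] The equivalence theorems for diffusions in \cite{MN,DH,DR,GL} concern an unknown drift and a known diffusion coefficient. Genon-Catalot and Lar\'edo \cite{GL}, who compare a diffusion with its Euler scheme, single out the unknown coefficient as an important open case. Rei\ss\ \cite{Re} treats an unknown volatility under observation noise, but as a deterministic function of time. In (\ref{X}) the same increments produce both the regressors and the regression errors, so there is no design on which one could condition.
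\item[{[B]}] For finite-dimensional parameters, (\ref{X}) is locally asymptotically mixed normal; see Dohnal \cite{Do} and Gobet \cite{Go}. Cl\'ement, Delattre and Gloter \cite{CDG} obtain an infinite-dimensional convolution theorem from this structure, and Mykland and Zhang \cite{MZ} use contiguity to freeze the volatility on blocks. These results do not bound the Le Cam distance over a function class. Nonparametric estimators of the coefficient go back to \cite{GLP,FZ}.
\item[{[C]}] For $d\ge2$ there is in general neither a local time nor a change of variables that makes $a$ constant. Neither is used here. The threshold is free of $d$ because only the restriction of $a$ to the path matters, and the graph of the path has parabolic dimension two.
\end{description}

As in \cite{GN}, we cut time into short blocks, couple likelihood ratios on each block, and add up Hellinger distances. The functional Hungarian construction used there applies to deterministic integrands. We need one for integrands that depend on the walk itself (Theorem \ref{kmt}). It follows the dyadic scheme of Koml\'os, Major and Tusn\'ady \cite{KMT}, and obtains the required independence from Basu's theorem. Dyadic couplings have been used for a different purpose, the simulation of L\'evy areas, by Davie \cite{Da} and by Flint and Lyons \cite{FL}.

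Applied directly, our coupling leaves a total error that does not tend to zero, because the spatial gradient of $a$ is of order one. We estimate this gradient from the past and remove it on each block by passing to normal coordinates. This proves the theorem for one special design. A coupling with feedback, of the kind used in ergodic theory \cite{HMS}, then shows that all accurate designs are equivalent.

\section{Background}

\subsection{Variance stabilization for covariance matrices}

Let $\Sy$ be the space of symmetric $d\times d$ matrices with the Frobenius inner product, and put $\mathcal K(L)=\{A\in\Sy:L^{-1}\Id\le A\le L\,\Id\}$. The Fisher metric of the family $N(0,A)$ is $\frac12\operatorname{tr}(A^{-1}MA^{-1}M)$, $M\in\Sy$. By Nash's theorem \cite{Na}, every smooth Riemannian manifold has a smooth isometric embedding in some $\R^q$. We fix such an embedding $\Gamma$ of the positive definite matrices, so that
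\begin{equation}\label{iso}
|D\Gamma(A)M|^2=\tfrac12\operatorname{tr}(A^{-1}MA^{-1}M).
\end{equation}
It is bi-Lipschitz on each $\mathcal K(L)$. For $d=1$ we take $\Gamma=2^{-1/2}\log$.

\subsection{Basic facts on statistical equivalence}

Write $\|P-Q\|=\sup_E|P(E)-Q(E)|$ and $H^2(P,Q)=1-\int\sqrt{dP\,dQ}$. Then $H^2\le\|P-Q\|\le\sqrt2H$, and $H^2$ is bounded by the relative entropy in either direction. The distance $\Delta$ is the infimum of the numbers $e$ such that each experiment can be mapped to the other by a Markov kernel, with total variation error at most $e$ for all parameters. All our spaces are standard Borel.

For two laws $\bP,\bQ$ of a finite sequence, let $H_j$ be the Hellinger distance between their conditional laws at step $j$. Then \cite[Theorem V.4.21]{JS}
\begin{equation}\label{JS}
\|\bP-\bQ\|\le C\Big(\|\bP_0-\bQ_0\|+\Big(\E_{\bP}\sum_{j\ge1}H_j^2\Big)^{1/2}\Big),
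\end{equation}
where $\bP_0,\bQ_0$ are the initial laws and $C$ is absolute.

\begin{lemma}\label{chain}
Let $\omega=(\omega_j)$ be a finite sequence adapted to a filtration $(\mathcal F_j)$ under $\bP$. Let $\bQ$ be a law with transition kernels $\bQ_j$. Suppose that on events $\Omega_j\in\mathcal F_{j-1}$ the squared Hellinger distance between $\mathcal L(\omega_j|\mathcal F_{j-1})$ and $\bQ_j(\cdot|\omega_0,\dots,\omega_{j-1})$ is at most a constant $h_j$. Then
\[
\|\mathcal L(\omega)-\bQ\|\le C\Big(\|\mathcal L(\omega_0)-\bQ_0\|+\big(\textstyle\sum h_j\big)^{1/2}+\bP\big(\bigcup\Omega_j^c\big)\Big).
\]
If $\Omega_j$ is determined by $\omega_0,\dots,\omega_{j-1}$, the last term may be replaced by $\bQ(\bigcup\Omega_j^c)$.
\end{lemma}

\begin{proof}
Extend $\bQ$ to the whole filtration: at step $j$ draw $\omega_j$ from $\bQ_j$, and draw the other variables from their $\bP$-conditional law given $\omega_j$ and $\mathcal F_{j-1}$. This does not change the conditional Hellinger distances. Let $\bQ'$ follow $\bQ$ until the first $j$ for which $\Omega_j$ fails, and the transitions of $\bP$ from then on. Apply (\ref{JS}) to $\bP$ and $\bQ'$. Finally, with $E=\bigcup\Omega_j^c$, we have $\|\bQ'-\bQ\|\le\bQ(E)=\bQ'(E)\le\bP(E)+\|\bP-\bQ'\|$.
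\end{proof}

\subsection{One step of a diffusion}

Let $\varrho((t,x),(s,y))=|t-s|^{1/2}+|x-y|$, and let $[h]$ denote the Lipschitz constant of $h$ for this metric. The next lemma is a case of the entropy estimate of Bogachev, R\"ockner and Shaposhnikov \cite{BRS}.

\begin{lemma}\label{step}
Let $dU=g(s,U)ds+c(s,U)^{1/2}dW$ with $U_0=u$. Suppose that $c$ has values in $\mathcal K(C_0)$, that $[c]\le\rho$, and that $|g-\mu|\le\rho$ for a vector $\mu$ with $|\mu|\le C_0$. Then for $\tau\le1$
\[
H^2\big(\mathcal L(U_\tau),N(u+\mu\tau,\tau c(0,u))\big)\le C(d,C_0)\rho^2\tau .
\]
\end{lemma}

\begin{proof}
Put $c_0=c(0,u)$ and let $\varphi_s$ be the density of $N(u+\mu s,sc_0)$. It solves the Fokker--Planck equation with diffusion matrix $c$ and drift
\[
\tilde g=\mu+\tfrac12\operatorname{div}c+\tfrac12(c-c_0)\nabla\log\varphi_s ,
\]
and $\int|\tilde g-g|^2\varphi_s\le C\rho^2$. A weakly continuous solution of such an equation with integrable coefficients is the flow of marginals of a weak solution of the corresponding SDE \cite[Theorem 2.5]{Tr}. By Girsanov's theorem this weak solution has relative entropy at most $C\rho^2\tau$ with respect to the law of $U$ on $[0,\tau]$.
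\end{proof}

\subsection{A Hungarian construction for stochastic integrals}

Let $e_1,\dots,e_k$ be independent $N(0,\Id)$ vectors in $\R^d$, and let $S_r=e_1+\dots+e_r$. Put $\psi(x)=2^{-1/2}(xx^\top-\Id)$. The variable $\psi(e_1)$ is centered and has identity covariance in $\Sy$.

\begin{theorem}\label{kmt}
For $k\ge2$ one can construct, together with $S$, \emph{independent} standard Brownian motions $W$ in $\R^d$ and $B$ in $\Sy$ on $[0,k]$ such that
\[
W_k=S_k,\qquad \max_r\|W_r-S_r\|_4\le C\log k,
\]
and such that, for every $h:[0,k]\times\R^d\to\Sy$,
\[
\Big\|\sum_{r=0}^{k-1}\langle h(r,S_r),\psi(e_{r+1})\rangle-\int_0^k\langle h(t,W_t),dB_t\rangle\Big\|_4
\le C\big(\sup|h|+[h]\sqrt k\log k\big).
\]
The construction does not depend on $h$, and $C$ depends only on $d$.
\end{theorem}

The proof is in Section \ref{sec:kmt}. It uses the following result of Bonis \cite[Theorem 1]{Bo}. For $p\ge2$, a normalized sum of $m$ i.i.d.\ centered vectors with identity covariance and a finite moment of order $p+2$ is within $Cm^{-1/2}$ of the standard normal law in the Wasserstein distance $\mathcal W_p$.

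\section{Main results}

\subsection{Notations and formulation of the problem}

Fix $L\ge2$ and $1\le\beta\le2$. Let $\Sigma=\Sigma(\beta,L)$ be the set of measurable pairs $\theta=(a,b)$ on $[0,1]\times\R^d$ such that $a$ has values in $\mathcal K(L)$, is differentiable in $x$, and
\begin{gather*}
|\nabla a|\le L,\qquad|b|\le L,\qquad|a(t,x)-a(s,x)|\le L|t-s|^{\beta/2},\\
|\nabla a(z)-\nabla a(z')|+|b(z)-b(z')|\le L\varrho(z,z')^{\beta-1}.
\end{gather*}
H\"older balls of higher smoothness are contained in a class with $\beta=2$. Put $t_i=i/n$. For $\Sigma'\subset\Sigma$ let $\mathcal E^n(\Sigma')$ be the experiment of observing $X_{t_1},\dots,X_{t_n}$ from (\ref{X}) with $\theta\in\Sigma'$. The starting point is known.

A \emph{design} $v$ is a rule
\[
V_t=v_i\big(t,Y_t;(Y_s,Z_s)_{s\le t_i}\big),\qquad t_i\le t<t_{i+1},
\]
where the $v_i$ are measurable, have values in $\mathcal K(4L)$, and are uniformly Lipschitz in the argument $Y_t$. The Lipschitz constant plays no role in our bounds. Without its two drift terms, (\ref{G}) has a unique strong solution, built step by step. By Girsanov's theorem (\ref{G}) therefore has a unique law, with density
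\[
\exp\Big\{n\!\int\! f\cdot dZ-\frac n2\!\int\!|f|^2dt+\!\int\! b^\top V^{-1}dY-\frac12\!\int\! b^\top V^{-1}b\,dt\Big\},\qquad f=\Gamma\circ a,
\]
where $f$ and $b$ are evaluated at $(t,Y_t)$. We call this experiment $\mathcal G^n_v(\Sigma')$.

The relevant scales are
\[
\delta=n^{-\frac1{\beta+1}},\qquad N=n\delta=\delta^{-\beta},\qquad\gamma=N^{-1/2},\qquad
\eta=\frac{\gamma}{\sqrt\delta}=\frac{\sqrt n}N=n^{-\frac{\beta-1}{2\beta+2}}.
\]
The accuracy of a design is measured by
\[
\mathcal T_t=\delta^{-1}\int_{(t-\delta)\vee0}^t|V_s-a(s,Y_s)|^2ds .
\]
Constants depend only on $d,\beta,L,\Gamma$ and the exponent $\eps$ below.

\begin{theorem}\label{main}
Let $1<\beta\le2$ and $\eps>0$. Suppose that a design $v$ satisfies
\begin{equation}\label{track}
\sup_{\theta\in\Sigma'}\bP_\theta\Big(\sup_{t\le1}\mathcal T_t\ge\kappa_n^2\Big)\le\pi_n .
\end{equation}
Then
\[
\Delta\big(\mathcal E^n(\Sigma'),\mathcal G^n_v(\Sigma')\big)\le C\big(n^{\eps}(\kappa_n+\gamma)\delta^{-1/2}+\pi_n\big).
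\]
\end{theorem}

\subsection{Local experiments}

For $(a_0,b_0)\in\Sigma$ let $\Sigma_0=\{(a,b)\in\Sigma:\sup|a-a_0|\le\kappa_n\}$. The design $V_t=a_0(t,Y_t)$ satisfies (\ref{track}) on $\Sigma_0$, with $2\kappa_n$ in place of $\kappa_n$ and $\pi_n=0$. This gives the following.

\begin{theorem}\label{local}
Let $1<\beta\le2$ and $\kappa_n=n^{-\alpha}$ with $\alpha>1/(2\beta+2)$, for instance $\alpha=1/4$. Uniformly in $a_0$, the experiment $\mathcal E^n(\Sigma_0)$ is asymptotically equivalent to observing the whole path $Y$ of the diffusion with coefficients $(a_0,b)$, together with
\[
dZ_t=\Gamma(a(t,Y_t))\,dt+n^{-1/2}dB_t ,
\]
where $B$ is independent of $Y$.
\end{theorem}

\subsection{Global experiments}

Let $\Pi(z)$ be a measurably chosen minimizer of $|\Gamma(A)-z|$ over $A\in\mathcal K(L)$. The \emph{moving average design} $v^\circ$ is $V_t=\Id$ for $t<t_1$, and
\[
V_t=\Pi\Big(\frac nj\big(Z_{t_i}-Z_{t_{i-j}}\big)\Big),\qquad j=i\wedge\lceil\sqrt n\,\rceil,\quad t_i\le t<t_{i+1}.
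\]
It does not depend on $\beta$. Its tracking error is about $n^{-1/4}$, the rate familiar from volatility filtering \cite{NF}.

\begin{theorem}\label{global}
Let $1<\beta\le2$. Then $\mathcal E^n(\Sigma)$ and $\mathcal G^n_{v^\circ}(\Sigma)$ are asymptotically equivalent. For every $\eps>0$,
\[
\Delta\big(\mathcal E^n(\Sigma),\mathcal G^n_{v^\circ}(\Sigma)\big)\le Cn^{-\frac{\beta-1}{4\beta+4}+\eps},
\]
and there is a design $v^*$ with
\[
\Delta\big(\mathcal E^n(\Sigma),\mathcal G^n_{v^*}(\Sigma)\big)\le Cn^{-\frac{\beta-1}{2\beta+2}+\eps}.
\]
\end{theorem}

\begin{theorem}\label{lower}
{\rm(i)} If $\beta=1$, then $\liminf_n\inf_v\Delta(\mathcal E^n(\Sigma),\mathcal G_v^n(\Sigma))>0$. This remains true if $b=0$ and $a$ is known not to depend on time.

{\rm(ii)} If $1<\beta\le2$, then $\inf_v\Delta(\mathcal E^n(\Sigma),\mathcal G_v^n(\Sigma))=n^{-\frac{\beta-1}{2\beta+2}+o(1)}$.
\end{theorem}

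Part (i) also excludes H\"older balls with exponent below one, since they contain the two coefficients used in its proof. We make no claim about the optimal rate for smoothness above two.

\section{Examples and applications}

\subsection{The scalar model}

Let $d=1$ and $b=0$. This is the model proposed in \cite{GN}, with $g(y,t)=a(t,y)$. For $\beta>1$ it is globally equivalent to
\[
dZ_t=\frac1{\sqrt2}\log a(t,Y_t)\,dt+\frac1{\sqrt n}dB_t,\qquad dY_t=V_t^{1/2}dW_t .
\]
The log-likelihood is now exactly quadratic in $\log a$.

\subsection{Homogeneous coefficients and local time}

Suppose in addition that $a=a(x)$, as in \cite{FZ}. In Theorem \ref{local} the path $Y$ is ancillary; let $\ell(x)$ be its occupation density on $[0,1]$. Given $Y$, the variables $\int u(Y_t)dZ_t$ are Gaussian with means $2^{-1/2}\int u\,\ell\log a\,dx$ and covariances $n^{-1}\int u_1u_2\,\ell\,dx$. By sufficiency, the local experiment is equivalent to observing $\ell$ and
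\[
d\tilde Z(x)=\sqrt{\ell(x)/2}\,\log a(x)\,dx+n^{-1/2}d\tilde B(x),\qquad x\in\R .
\]
The experience of one-dimensional regression would suggest the threshold $1/2$ here. By Theorem \ref{lower}(i) the approximation fails already for Lipschitz coefficients.

\subsection{Deterministic covariance}

If $a=a(t)$ and $b=0$, then $Y$ is a parameter-free randomization of $Z$ and can be discarded. What remains is $dZ_t=\Gamma(a(t))dt+n^{-1/2}dB_t$, under a H\"older condition with exponent $\beta/2>1/2$. For $d=1$ this is the Gaussian variance example of \cite{GN}, with local averages of $a$ in place of point values.

\section{Local approximation}

\subsection{Proof of the Hungarian construction}\label{sec:kmt}

Put $\rho=[h]$. We write $O_p(x)$ for a random variable whose $L^p$ norm is at most $Cx$.

\emph{Step 1: the tree.} Starting from $[0,k]$, split each interval $I=[i,j]$ of length $m\ge2$ at $l=\lfloor(i+j)/2\rfloor$ into $I'$ and $I''$, of lengths $m'$ and $m''$. Intervals of length one are leaves. Let $c_I=(m'm''/m)^{1/2}$, which is of order $\sqrt m$. Let $\phi_I$ be the tent function on $I$ with height one at $l$, and let $\ell_I$ interpolate $S$ linearly between $i$ and $j$. The variables $\xi_I=c_I^{-1}(S_l-\ell_I(l))$ are independent $N(0,\Id)$, and independent of $S_k$. Put
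\[
\bar e_I=\frac{S_j-S_i}{\sqrt m},\qquad Q_I=\sum_{i<r\le j}e_re_r^\top-\bar e_I\bar e_I^\top,\qquad T_I=\frac{Q_I-(m-1)\Id}{\sqrt2}.
\]
Then $Q_I=Q_{I'}+Q_{I''}+\xi_I\xi_I^\top$, so $Q_I$ is Wishart with $m-1$ degrees of freedom. Moreover
\begin{equation}\label{anova}
\begin{gathered}
T_I=T_{I'}+T_{I''}+\psi(\xi_I),\qquad\sum_{i<r\le j}\psi(e_r)=T_I+\psi(\bar e_I),\\
\psi(\bar e_{I'})+\psi(\bar e_{I''})-\psi(\bar e_I)=\psi(\xi_I).
\end{gathered}
\end{equation}
Define $\zeta_I=c_I^{-1}\big(T_{I'}-\frac{m'}mT_I\big)$.

\emph{Step 2: Gaussian variables at a node.} We construct a standard normal pair $(\tilde\xi_I,\tilde\zeta_I)$ in $\R^d\times\Sy$. It is a function of $(Q_{I'},Q_{I''},\xi_I)$ and of fresh randomness attached to $I$, it is \emph{independent of $Q_I$}, and
\begin{equation}\label{node}
|\tilde\xi_I-\xi_I|+|\tilde\zeta_I-\zeta_I|=O_8(m^{-1/2}).
\end{equation}
For $m\le d$ take a fresh independent pair. For $m>d$ let $\mathsf L$ be the lower triangular Cholesky factor of $Q_I/(m-1)$, and put
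\[
\xi^\circ=\mathsf L^{-1}\xi_I,\qquad\zeta^\circ=(\sqrt2c_I)^{-1}\big(\mathsf L^{-1}Q_{I'}\mathsf L^{-\top}-m'\,\Id\big).
\]
This pair is unchanged when all $e_r$ are multiplied by a lower triangular matrix with positive diagonal. It is therefore ancillary for the covariance of the $e_r$, while $Q_I$ is complete and sufficient for $(Q_{I'},Q_{I''},\xi_I)$. By Basu's theorem $(\xi^\circ,\zeta^\circ)$ is independent of $Q_I$.

We have $\mathsf L=\Id+O_{16}(m^{-1/2})$ and $\mathsf L\zeta^\circ\mathsf L^\top=\zeta_I+O_8(m^{-1/2})$. The event $|\mathsf L-\Id|>1/2$ has probability at most $Ce^{-cm}$, and $|\xi^\circ|+|\zeta^\circ|\le C\sqrt m$ always. Hence $(\xi^\circ,\zeta^\circ)=(\xi_I,\zeta_I)+O_8(m^{-1/2})$. Also
\[
\zeta_I=c_I^{-1}\Big(\frac{m''}mT_{I'}-\frac{m'}mT_{I''}\Big)+O_8(m^{-1/2}),
\]
where $T_{I'},T_{I''},\xi_I$ are independent. By Bonis' theorem, $T_{I'}$ and $T_{I''}$ can be coupled with centered normal variables of variances $m'$ and $m''$, with errors $O_8(1)$. So the law of $(\xi^\circ,\zeta^\circ)$ is within $Cm^{-1/2}$ of the standard normal law in $\mathcal W_8$. Draw $(\tilde\xi_I,\tilde\zeta_I)$ from $(\xi^\circ,\zeta^\circ)$ according to an optimal coupling.

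\emph{Step 3: the Brownian motions.} On each leaf take fresh independent Brownian bridges $w_I$ in $\R^d$ and $B_I$ in $\Sy$, extended by zero outside $I$. For the other intervals put
\[
w_I=w_{I'}+w_{I''}+c_I\tilde\xi_I\phi_I,\qquad B_I=B_{I'}+B_{I''}+c_I\tilde\zeta_I\phi_I .
\]
We claim that $w_I$ and $B_I$ are Brownian bridges and that $w_I,B_I,Q_I$ are independent. If this holds for $I'$ and $I''$, the four bridges are independent of $(Q_{I'},Q_{I''},\xi_I)$ and so of $(\tilde\xi_I,\tilde\zeta_I,Q_I)$. The claim for $I$ follows from Step 2 and L\'evy's construction.

All these variables are measurable for the $\sigma$-field $\mathcal I_I$ generated by the $\xi$'s and the fresh randomness of the subtree of $I$. This $\sigma$-field is independent of $(S_i,S_j)$. Put $W^I=\ell_I+w_I$.

At the root $I=[0,k]$, use Bonis' theorem to draw from $T_I$ a centered normal variable $\tilde T$ of variance $k$, with $\tilde T-T_I=O_4(1)$. Set $W=W^I$ and $B_t=B_I(t)+t\tilde T/k$. These are independent Brownian motions, and $W_k=S_k$. Since $W_r-S_r=\sum_Ic_I(\tilde\xi_I-\xi_I)\phi_I(r)$ has $O(\log k)$ nonzero terms, (\ref{node}) gives the bound on $W_r-S_r$.

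\emph{Step 4: the error at a node.} Define
\begin{gather*}
F_I=\sum_{i\le r<j}\langle h(r,S_r),\psi(e_{r+1})\rangle,\qquad M_I=\E[F_I|S_i,S_j],\\
\nu_I(dt)=dB_I(t)+T_I\,dt/m,\qquad\tilde F_I=\int_I\langle h(t,W^I_t),\nu_I(dt)\rangle .
\end{gather*}
The last integral is a Wiener integral conditionally on $W^I$, which is independent of $(B_I,T_I)$. Thus $D_I=F_I-M_I-\tilde F_I$ is centered given $(S_i,S_j)$. Put $R_I=D_I-D_{I'}-D_{I''}$, and $R_I=D_I$ for a leaf. We show that
\begin{equation}\label{R}
R_I=O_4(\rho\sqrt m).
\end{equation}
For a leaf, $F_I=M_I$, and $\tilde F_I=O_4(\rho)$ because a bridge integrates constants to zero. Now let $m\ge2$ and put $h_I=h(j,S_j)$.

For $i\le r<j$ write $u=j-r$ and $y=(S_j-S_r)/\sqrt u$. The conditional mean of $\psi(e_{r+1})$ given $S_0,\dots,S_r,S_j$ is $\psi(y)/u$. Also $|h(r,S_r)-h_I|\le\rho\sqrt u(1+|y|)$. Since $\sum_{u\le m}u^{-1/2}\le2\sqrt m$, (\ref{anova}) gives
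\begin{equation}\label{M}
M_I=\langle h_I,\psi(\bar e_I)\rangle+O_4(\rho\sqrt m).
\end{equation}
Apply this to $I,I',I''$ and use (\ref{anova}) again:
\begin{equation}\label{M2}
M_{I'}+M_{I''}-M_I=\langle h_I,\psi(\xi_I)\rangle+O_4(\rho\sqrt m).
\end{equation}

Let $(\hat W,\hat\nu)$ equal $(W^{I'},\nu_{I'})$ on $I'$ and $(W^{I''},\nu_{I''})$ on $I''$. Then
\[
\tilde F_I-\tilde F_{I'}-\tilde F_{I''}=\int_I\langle h(t,W^I_t),\nu_I-\hat\nu\rangle+\int_I\langle h(t,W^I_t)-h(t,\hat W_t),\hat\nu\rangle .
\]
The measure $\nu_I-\hat\nu$ has constant density on $I'$ and on $I''$. Its masses there are $c_I(\tilde\zeta_I-\zeta_I)$ and $\psi(\xi_I)-c_I(\tilde\zeta_I-\zeta_I)$, both $O_8(1)$. Since $\sup_I|h(t,W_t^I)-h_I|=O_8(\rho\sqrt m)$, the first integral equals $\langle h_I,\psi(\xi_I)\rangle+O_4(\rho\sqrt m)$.

In the second integral, $W^I-\hat W=c_I(\tilde\xi_I-\xi_I)\phi_I$, so the supremum of the integrand is $O_8(\rho)$. The terms $T_{I'},T_{I''}$ in $\hat\nu$ are $O_8(\sqrt m)$. The bridges $B_{I'},B_{I''}$ are independent of the pair $(W^I,\hat W)$ by Step 3. Hence this integral is $O_4(\rho\sqrt m)$. As $F_I=F_{I'}+F_{I''}$, comparison with (\ref{M2}) proves (\ref{R}).

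\emph{Step 5: summation.} Each $R_I$ is a function of $(S_i,S_j)$ and $\mathcal I_I$, and is centered given $(S_i,S_j)$. Consider all intervals of one generation. Given $S$ at their endpoints, the $R_I$ are independent and centered. By Burkholder's inequality and (\ref{R}) their sum is $O_4(\rho\sqrt k)$. There are $O(\log k)$ generations, so
\[
D_{[0,k]}=\sum_IR_I=O_4(\rho\sqrt k\log k).
\]
By (\ref{M}), $M_{[0,k]}=O_4(\sup|h|+\rho\sqrt k)$. Finally $\tilde F_{[0,k]}$ differs from $\int\langle h(t,W_t),dB_t\rangle$ by at most $\sup|h|\,|T_{[0,k]}-\tilde T|$. This proves Theorem \ref{kmt}. \qed

\subsection{Doubly local experiments}

Let $k\ge16$, and consider parameters $(h,\mu)$ with
\begin{equation}\label{small}
\sup|h|\le k^{-1/2},\qquad[h]\le k^{-1},\qquad|\mu|\le k^{-1/2}.
\end{equation}
Let $P_{h,\mu}$ be the law of the Markov chain $S_0=0,S_1,\dots,S_k$ whose increment from $(r,S_r)$ is $N(\mu,\Id+h(r,S_r))$. Let $Q_{h,\mu}$ be the law on $[0,k]$ of
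\[
dU_t=\mu\,dt+dW_t,\qquad d\tilde Z_t=2^{-1/2}h(t,U_t)\,dt+dB_t ,
\]
started at zero. We say that a kernel \emph{preserves the endpoint} if its output path ends where its input path ends.

\begin{proposition}\label{doubly}
There are endpoint preserving kernels, not depending on $(h,\mu)$, that map $P_{h,\mu}$ to $Q_{h,\mu}$ and $Q_{h,\mu}$ to $P_{h,\mu}$ with squared Hellinger errors at most $Ck^{-1}\log^2k$.
\end{proposition}

\begin{proof}
Realize $P_{0,0}$ and $Q_{0,0}$ as in Theorem \ref{kmt}. Take as kernels the conditional laws of $(W,B)$ given $S$ and of $S$ given $(W,B)$. Let $\Lambda$ and $\Lambda'$ be the two likelihood ratios with respect to $(0,0)$. Both errors are bounded by
\[
\E(\sqrt\Lambda-\sqrt{\Lambda'})^2\le\big(\|\Lambda\|_2+\|\Lambda'\|_2\big)\,\|\log\Lambda-\log\Lambda'\|_4^2 .
\]
By (\ref{small}) each step multiplies $\E\Lambda^2$ by at most $1+C/k$. So $\|\Lambda\|_2\le C$, and likewise $\|\Lambda'\|_2\le C$.

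Write $h_r=h(r,S_r)$ and $g_r=\Id-(\Id+h_r)^{-1}=h_r+O(k^{-1})$. Step $r$ contributes to $\log\Lambda$ the amount
\[
2^{-1/2}\langle g_r,\psi(e_{r+1})\rangle-\tfrac14|h_r|^2+\mu^\top(\Id-g_r)e_{r+1}-\tfrac12|\mu|^2+O(k^{-3/2}).
\]
The martingales $\sum\langle g_r-h_r,\psi(e_{r+1})\rangle$ and $\sum\mu^\top g_re_{r+1}$ are $O_4(k^{-1/2})$. Therefore
\begin{align*}
\log\Lambda&=2^{-1/2}\sum\langle h_r,\psi(e_{r+1})\rangle-\tfrac14\sum|h_r|^2+\mu\cdot S_k-\tfrac k2|\mu|^2+O_4(k^{-1/2}),\\
\log\Lambda'&=2^{-1/2}\int\langle h(t,W_t),dB_t\rangle-\tfrac14\int|h(t,W_t)|^2dt+\mu\cdot W_k-\tfrac k2|\mu|^2 .
\end{align*}
By Theorem \ref{kmt} and (\ref{small}), the first terms differ by $O_4(k^{-1/2}\log k)$, and so do the second terms. The terms in $\mu$ coincide.
\end{proof}

\subsection{Normal coordinates and the approximation on one block}\label{sec:coord}

Let $x_*\in\R^d$ and $A\in\mathcal K(L)$, and let $G:\R^d\to\Sy$ be linear with $|G|\le L$. Put $y=A^{-1/2}(x-x_*)$ and write $A^{-1/2}G(A^{1/2}y)A^{-1/2}=\sum_ly_l\tilde G_l$. The quadratic map $p:\R^d\to\R^d$ given by
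\[
p_i(y)=\tfrac14\sum_{j,l}\big(\tilde G_{l,ij}+\tilde G_{j,il}-\tilde G_{i,jl}\big)y_jy_l
\]
satisfies $Dp+Dp^\top=\sum_ly_l\tilde G_l$. Fix a smooth cutoff $\chi$, depending only on $d$ and $L$, that equals one near zero and has so small a support that $|D(\chi p)|\le1/2$. Define
\[
\Phi(s,x)=y-\chi(y)p(y)+\tfrac s2\sum_j\partial_j^2p,\qquad J(x)=D_x\Phi,\qquad a_*(x)=J(x)^{-1}J(x)^{-\top}.
\]
Each $\Phi(s,\cdot)$ is a diffeomorphism of $\R^d$. The function $a_*$ has values in $\mathcal K(4L)$ and bounded first and second derivatives, and
\begin{equation}\label{astar}
a_*(x_*)=A,\qquad\nabla a_*(x_*)=G .
\end{equation}

From now on $1<\beta\le2$, $\eps\in(0,1/24)$ is fixed, and $n$ is large. Put $k_0=\lceil n^{1/3}\rceil$. Let $m,k$ be integers with
\begin{equation}\label{mk}
k_0\le m\le N,\qquad\tfrac14n^{-4\eps}m\le k\le n^{-4\eps}m .
\end{equation}
Consider a block $[t,t+k/n]$ on which both $X$ and $Y$ start at $x_*$. The \emph{discrete block} consists of the $k$ observations of (\ref{X}). The \emph{Gaussian block} consists of $Y$ and the increments of $Z$ from (\ref{G}), with $V=a_*(Y)$.

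\begin{proposition}\label{block}
There are endpoint preserving kernels between the two blocks, in both directions, depending measurably on $(x_*,A,G)$ and not on $\theta$. Their squared Hellinger errors are at most $Ck^{-1}\log^2n$ for all $\theta\in\Sigma$ such that
\begin{equation}\label{good}
|A-a(t,x_*)|\le n^\eps m^{-1/2},\qquad|G-\nabla a(t,x_*)|\le n^\eps\sqrt n/m .
\end{equation}
\end{proposition}

\begin{proof}
Put $R=(m/n)^{1/2}$. Since $m\le N$, we have $R^\beta\le m^{-1/2}$ and $R^{\beta-1}\le\sqrt n/m$. Let $s$ be the time since $t$. On the cylinder $s\le R^2$, $|x-x_*|\le CR$, Taylor's formula and (\ref{astar}) give
\begin{equation}\label{taylor}
\begin{aligned}
|a-a_*|&\le C\big(|A-a(t,x_*)|+R|G-\nabla a(t,x_*)|+R^\beta\big),\\
[a-a_*]&\le C\big(|G-\nabla a(t,x_*)|+R^{\beta-1}\big).
\end{aligned}
\end{equation}
Regard $h=J(a-a_*)J^\top$ as a function of $s$ and $u=\Phi(s,x)$. For $s\le k/n$ and $|u|\le R$, (\ref{good}) and (\ref{mk}) yield
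\[
|h|\le Cn^\eps m^{-1/2}\le k^{-1/2},\qquad[h]\le Cn^\eps\sqrt n/m\le\sqrt n/k .
\]

By It\^o's formula, $\Phi(s,X_{t+s})$ has diffusion matrix $\Id+h$. In this region its drift is
\[
Jb-\tfrac12D^2p:(A^{-1/2}aA^{-1/2}-\Id),
\]
which differs from $\mu=A^{-1/2}b(t,x_*)$ by at most $Cn^\eps\sqrt n/m\le\sqrt n/k$. The process $U_s=\Phi(s,Y_{t+s})$ has diffusion matrix $\Id$. Its drift is given by the same formula with $a_*$ in place of $a$, and obeys the same bound.

Both processes start at zero. They leave the ball $|u|\le R$ during the block with probability at most $C\exp(-cR^2n/k)\le C\exp(-cn^{4\eps})$. At this cost we may change the coefficients outside the ball. We extend $h$ and the drifts by composing them with the projection onto the ball. The bounds above then hold everywhere.

In the discrete block, Lemma \ref{step} shows that each transition is within $H^2\le Ck^{-2}$ of $N(u+\mu/n,(\Id+h(s,u))/n)$. Hellinger affinities bounded below at each step multiply, so the total error is at most $C/k$. After multiplying time by $n$ and space by $\sqrt n$, we obtain a law $P_{h,\mu}$ satisfying (\ref{small}).

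In the Gaussian block put $O(x)M=\sqrt2\,D\Gamma(a_*(x))(J^{-1}MJ^{-\top})$ for $M\in\Sy$. By (\ref{iso}), $O(x)$ is a known linear isometry from $\Sy$ into $\R^q$, and in the ball
\[
\Gamma(a)=\Gamma(a_*)+2^{-1/2}Oh+O(|h|^2).
\]
Drop the last term and replace the drift of $U$ by $\mu$. By Girsanov's theorem the relative entropy cost is at most $C(k\cdot k^{-2}+\frac kn\cdot\frac n{k^2})\le C/k$. In the modified model put $d\tilde Z=O(Y)^\top(dZ-\Gamma(a_*(Y))ds)$. Conversely, a process with the law of $Z$ is recovered as
\[
\Gamma(a_*(Y))\,ds+O(Y)\,d\tilde Z+n^{-1/2}(\Id-OO^\top)\,dB',
\]
with an independent Brownian motion $B'$. The pair $(\sqrt n\,U_{r/n},\,n\tilde Z_{r/n})_{r\le k}$ has law $Q_{h,\mu}$, with the same rescaled parameters as before.

Now apply Proposition \ref{doubly}. Endpoints are preserved because both blocks were transformed by the same bijection $\Phi(k/n,\cdot)$.
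\end{proof}

\section{Global approximation}

\subsection{The preliminary estimator}

Write $U\prec u$ if, for all $\eps',D>0$, we have $\bP_\theta(|U|>n^{\eps'}u)\le C(\eps',D)n^{-D}$, uniformly in $\theta\in\Sigma$, in the design, and in the time index. Such bounds survive unions of polynomially many events. The coefficients of $Y$ are bounded, so its oscillation on an interval of length $w$ is $\prec\sqrt w$. The function $f=\Gamma\circ a$ satisfies the same smoothness conditions as $a$, with another constant.

\begin{lemma}\label{est}
Let $t=t_i$ with $i\ge k_0$, and let $m=i\wedge\lfloor N\rfloor$. In $\mathcal G_v^n$ there are estimators $A\in\mathcal K(L)$ and $G$, with $|G|\le L$, based on the observations up to time $t$, such that
\[
A-a(t,Y_t)\prec m^{-1/2},\qquad G-\nabla a(t,Y_t)\prec\sqrt n/m .
\]
\end{lemma}

\begin{proof}
Put $w=m/n$. For $t-w\le s\le t$ let $\mathsf x_s=(1,w^{-1/2}(Y_s-Y_{t-w}))\in\R^{1+d}$, and put $\mathsf M=w^{-1}\int_{t-w}^t\mathsf x_s\mathsf x_s^\top ds$. We first prove that $\mathsf M^{-1}\prec1$.

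Let $y_u=w^{-1/2}(Y_{t-w+uw}-Y_{t-w})$ for $u\in[0,1]$, and let $\lambda=n^{-\eps'}$ with $\eps'$ small. Outside an event of probability $O(n^{-D})$ the following hold.
\begin{itemize}
\item $|y_u-y_{u'}|\le\lambda^{-1}|u-u'|^{1/3}$ for all $u,u'$. This follows from Kolmogorov's criterion with high moments.
\item $\sup_u|e\cdot y_u|\ge\lambda$ for all unit vectors $e$. For fixed $e$, the process $e\cdot y$ is a Brownian motion run for time at least $1/(4L)$, plus a drift of size at most $L\sqrt w\le\lambda$. So it stays in $[-2\lambda,2\lambda]$ with probability at most $C\exp(-c\lambda^{-2})$. Use a $\lambda^2$-net of directions and the first property.
\end{itemize}
For a unit vector $(c_0,c)$ it follows that $\sup_u|c_0+c\cdot y_u|\ge\max(|c_0|,|c|\lambda-|c_0|)\ge\lambda/4$. By the first property, $|c_0+c\cdot y_u|\ge\lambda/8$ on an interval of length $(\lambda^2/8)^3$. Thus the least eigenvalue of $\mathsf M$ is at least a constant times $\lambda^8$, which proves $\mathsf M^{-1}\prec1$.

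Let $\Theta=(f,\sqrt w\,\nabla f)(t-w,Y_{t-w})$. Then $f(s,Y_s)-\Theta\mathsf x_s\prec w^{\beta/2}\le m^{-1/2}$ uniformly on the window, and $w^{-1}n^{-1/2}\int dB_s\,\mathsf x_s^\top\prec m^{-1/2}$. Hence the least squares estimator $\hat\Theta=(w^{-1}\int dZ_s\,\mathsf x_s^\top)\mathsf M^{-1}$ satisfies $\hat\Theta-\Theta\prec m^{-1/2}$.

Consequently $\hat\Theta\mathsf x_t$ and the last $d$ columns of $\hat\Theta$ estimate $(f,\sqrt w\,\nabla f)(t,Y_t)$ with error $\prec m^{-1/2}$. Choose an admissible $(A,G)$ for which $(\Gamma(A),\sqrt w\,D\Gamma(A)G)$ is nearest to this estimate. The claim follows because $\Gamma$ is bi-Lipschitz and $(mw)^{-1/2}=\sqrt n/m$.
\end{proof}

The moving average design is simpler. With a window of $j\le\lceil\sqrt n\,\rceil$ steps, its bias is $\prec(j/n)^{1/2}\le Cj^{-1/2}$ and its noise is $\prec j^{-1/2}$. Hence, uniformly in $t$,
\begin{equation}\label{ma}
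V_t-a(t,Y_t)\prec\min(1+nt,\sqrt n)^{-1/2}\qquad\text{for }v=v^\circ .
\end{equation}

\emph{The design $v^*$.} On the initial block $[0,k_0/n]$ use $v^\circ$. A later block that starts at $t_i$ has $m=i\wedge\lfloor N\rfloor$ and length $k=\lceil n^{-4\eps}m/4\rceil$ steps. If fewer than $2k$ steps remain, it takes all of them. Thus (\ref{mk}) holds for every block. On such a block put $V_t=a_*(Y_t)$, where $a_*$ is built from $x_*=Y_{t_i}$ and the estimators of Lemma \ref{est}.

Put $\Xi_t=D\Gamma(A)G$ on these blocks and $\Xi_t=0$ on the initial one. By Lemma \ref{est}, (\ref{taylor}) and (\ref{ma}), uniformly in $t$,
\begin{gather*}
V_t-a(t,Y_t)\prec\min(1+nt,N)^{-1/2},\\
\Xi_t-\nabla f(t,Y_t)\prec\vartheta(t):=\min\Big(1,\frac{\sqrt n}{nt\wedge N}\Big).
\end{gather*}
Integration gives
\begin{equation}\label{vstar}
\sup_t\mathcal T_t\prec\gamma^2\ \text{ for }v=v^*,\qquad\int_0^1\vartheta^2dt\le2n^{-1/2}+\eta^2\le3\eta^2 .
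\end{equation}

\subsection{The initial block}

No estimator is available at time zero, but the first block is essentially parametric. The Gaussian approximation below is of the classical parametric kind; compare Mammen \cite{Ma}.

\begin{lemma}\label{first}
There are endpoint preserving kernels between the restrictions of $\mathcal E^n(\Sigma)$ and $\mathcal G^n_{v^\circ}(\Sigma)$ to $[0,k_0/n]$, in both directions, with total variation errors at most $Cn^{-1/6}\log^3n$.
\end{lemma}

\begin{proof}
Put $\tau=k_0/n$ and $A_0=a(0,x_0)$. By Lemma \ref{step} with $\mu=0$, the transition of $X$ from time $t_i$ is within $H^2\le C(n^{-1}+|a(t_i,X_{t_i})-A_0|^2)$ of $N(X_{t_i},A_0/n)$. This bound has mean at most $C\tau$. By (\ref{JS}) we may replace $X$ by a Gaussian random walk, at a cost $Ck_0/\sqrt n$. For the walk, the endpoint $N(x_0,\tau A_0)$ and the rescaled sample covariance $\hat A$ of the increments are independent and jointly sufficient. The matrix $(k_0-1)\hat A$ is Wishart with $k_0-1$ degrees of freedom and scale $A_0$.

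In (\ref{G}) replace the signal by $\Gamma(A_0)$ and $b$ by zero. The relative entropy cost is at most $C(n\tau^2+\tau)\le Ck_0^2/n$. Now $Z$ is a Brownian motion with constant drift. Given $Z$, the path $Y$ has a parameter-free Gaussian law, with $Y_\tau\sim N(x_0,\int_0^\tau V_tdt)$. Since $\E|V_t-A_0|\le C(1+nt)^{-1/2}$, we have
\[
\E\Big|\tau^{-1}\int_0^\tau V_t\,dt-A_0\Big|\le Ck_0^{-1/2}.
\]
At a cost $Ck_0^{-1/2}$ we may therefore give $Y_\tau$ the law $N(x_0,\tau A_0)$, independently of $Z$, keeping the conditional law of $Y$ given $(Z,Y_\tau)$. Then $Y_\tau$ and $Z_\tau/\tau\sim N(\Gamma(A_0),\Id/k_0)$ are independent and jointly sufficient.

It remains to compare $\hat A$ with $N(\Gamma(A_0),\Id/k_0)$. By the local limit theorem, $\hat A$ is within $Ck_0^{-1/2}$ in total variation of the normal law with mean $A_0$ and covariance $k_0^{-1}$ times the inverse Fisher metric. This is uniform in $A_0$, by linear invariance.

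The positive definite cone is contractible, so the normal bundle of $\Gamma$ has a smooth orthonormal frame $\mathsf n(A)$. The map $\Psi(A,z)=\Gamma(A)+\mathsf n(A)z$ is a diffeomorphism on a neighborhood of $\mathcal K(L)\times\{0\}$. Adjoin an independent $z\sim N(0,\Id/k_0)$. By (\ref{iso}), the linearization of $\Psi$ at $(A_0,0)$ maps the normal approximation of $(\hat A,z)$ exactly to $N(\Gamma(A_0),\Id/k_0)$. On a ball of radius $k_0^{-1/2}\log n$, which carries all but negligible mass, using $\Psi$ instead of its linearization changes the log-density by $O(k_0^{-1/2}\log^3n)$. Thus $\Psi$ and the first component of $\Psi^{-1}$, extended arbitrarily, give the two kernels.
\end{proof}

\subsection{Global equivalence for the design $v^*$}

\begin{proposition}\label{star}
$\Delta(\mathcal E^n(\Sigma),\mathcal G^n_{v^*}(\Sigma))\le Cn^{4\eps}\eta\log^3n$.
\end{proposition}

\begin{proof}
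In either direction, transform the data block by block. Use Lemma \ref{first} for the initial block and Proposition \ref{block} afterwards. At the start of each block, compute $(A,G)$ from the past of $(Y,Z)$, whether that past is observed or simulated. Endpoints are preserved, so $X$ and $Y$ start every block at the same point. By the Markov property of $X$ and the definition of $v^*$, the conditional laws of the source and the target on the next block are those in Proposition \ref{block}.

Apply Lemma \ref{chain}, with $\Omega_j$ the event (\ref{good}) for block $j$. By Lemma \ref{est}, some $\Omega_j$ fails with probability at most $C/n$ under the law of $\mathcal G^n_{v^*}$. This law is the source in one direction and the target in the other, and Lemma \ref{chain} covers both cases.

Each index $r$ in a block satisfies $r\wedge N\le3m$. Hence
\[
\sum_{\text{blocks}}\frac1k\le Cn^{8\eps}\sum_{r=k_0}^n(r\wedge N)^{-2}\le Cn^{8\eps}\Big(\frac1{k_0}+\frac n{N^2}\Big)\le Cn^{8\eps}\eta^2,
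\]
because $\eta\ge n^{-1/6}$. The same inequality absorbs the error of the initial block.
\end{proof}

\subsection{Changing the design}

\begin{proposition}\label{change}
Let $v$ satisfy (\ref{track}), and put $\kappa=\kappa_n+n^\eps\gamma$. Then
\[
\Delta(\mathcal G^n_v(\Sigma'),\mathcal G^n_{v^*}(\Sigma'))\le C(n^\eps\kappa\delta^{-1/2}+\pi_n).
\]
\end{proposition}

\begin{proof}
We may assume that $\kappa\le\sqrt\delta$. Let $(Y,Z)$ be observed under one of the two designs, and put $\sigma=V^{1/2}$. Define $(Y',Z')$, started at $(x_0,0)$, by
\begin{equation}\label{feedback}
dY'=\sigma'\sigma^{-1}dY-\delta^{-1}D\,dt,\qquad dZ'=dZ+\Xi D\,dt,\qquad D=Y'-Y .
\end{equation}
Here $\sigma'=(V')^{1/2}$, and $V'$ is the other design applied to $(Y',Z')$. The process $\Xi$ is computed from whichever pair uses $v^*$; call the path of that pair $Y^*$. On each grid interval (\ref{feedback}) has Lipschitz coefficients. The laws of $(Y,Z)$ are mutually equivalent, so the solution is a function of the data that does not involve $\theta$.

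Under $\bP=\bP_\theta$ we can write
\[
dY'=b(t,Y')dt+\sigma'(dW+u\,dt),\qquad dZ'=f(t,Y')dt+n^{-1/2}(dB+z\,dt),
\]
where
\begin{align*}
|u|&\le C\big(|\sigma'-\sigma|+|D|^{\beta-1}+\delta^{-1}|D|\big),\\
|z|&=\sqrt n\,|f(t,Y)-f(t,Y')+\Xi D|\le C\sqrt n\,\big(|\Xi-\nabla f(t,Y^*)|\,|D|+|D|^\beta\big).
\end{align*}
Moreover
\[
|\sigma'-\sigma|\le C\big(|V-a(t,Y)|+|V'-a(t,Y')|+|D|\big).
\]
Let $\tau$ be the first time at which one of the following occurs: the quantity $\mathcal T_t$ of either pair reaches $\kappa^2$; or $|\Xi_t-\nabla f(t,Y_t^*)|\ge n^\eps\vartheta(t)$; or $\int_0^t(|u|^2+|z|^2)ds$ reaches one.

For $t\le\tau$ the difference $D_t$ coincides with
\[
\bar D_t=\int_0^te^{-(t-s)/\delta}\mathbf 1_{s\le\tau}(\sigma'-\sigma)\big(dW+\sigma^{-1}b(s,Y)ds\big).
\]
The number $x=\sup_t\|\bar D_t\|_4^2$ is finite. The Burkholder--Davis--Gundy inequality gives
\[
x\le C\sup_t\Big\|\int_0^te^{-(t-s)/\delta}\mathbf 1_{s\le\tau}|\sigma'-\sigma|^2ds\Big\|_2\le C\delta(\kappa^2+x).
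\]
So $x\le C\delta\kappa^2$ for large $n$. Using (\ref{vstar}) we obtain
\[
\E\int_0^{\tau\wedge1}(|u|^2+|z|^2)dt\le C\Big(\frac{\kappa^2}\delta+(\delta\kappa^2)^{\beta-1}+n^{1+2\eps}\eta^2\delta\kappa^2+n(\delta\kappa^2)^\beta\Big).
\]
Now $\delta^{\beta-1}=\gamma^2/\delta$, $n\eta^2\delta=n\delta^\beta=1/\delta$ and $\gamma\le\kappa\le1$. The right side is therefore at most $\omega^2:=Cn^{2\eps}\kappa^2/\delta$. We may assume that $\omega\le1$.

Let $\bQ$ be the Girsanov transform of $\bP$ that removes $u$ and $z$ up to $\tau\wedge1$. Pinsker's inequality gives $\|\bP-\bQ\|\le\omega$. Under $\bQ$ the pair $(Y',Z')$ solves the target system up to $\tau\wedge1$. On an enlarged space it can be continued from there to a solution on $[0,1]$, which has the target law.

By (\ref{track}) and the bounds for $v^*$, stopping caused by the source pair has $\bP$-probability at most $\pi_n+C/n$. Stopping caused by the target pair has $\bQ$-probability at most $\pi_n+C/n$. Stopping caused by the integral has $\bP$-probability at most $\omega^2$. Hence $\bQ(\tau\le1)\le C(\pi_n+\omega)$. The law of $(Y',Z')$ under $\bP$ is within $\|\bP-\bQ\|+\bQ(\tau\le1)$ of the target law. The argument applies in both directions.
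\end{proof}

\begin{proof}[Proof of Theorems \ref{main} and \ref{global}]
Theorem \ref{main} follows from Propositions \ref{star} and \ref{change}, since $\eps$ is arbitrarily small. Proposition \ref{star} is also the second assertion of Theorem \ref{global}. For $v^\circ$, (\ref{ma}) gives $\sup_t\mathcal T_t\prec n^{-1/2}$. Apply Theorem \ref{main} with $\kappa_n=n^{-1/4+\eps}$, and note that $n^{-1/4}\delta^{-1/2}=n^{-(\beta-1)/(4\beta+4)}$.
\end{proof}

\section{Lower bounds}

In this section $b=0$, and $a$ is the identity matrix except for the entry $a_{11}$.

\subsection{Failure at $\beta=1$}

Oscillations of $a$ on the scale $n^{-1/2}$ bias the positions of the observations, and the white noise model misses this information. Choose a smooth $2\pi$-periodic function $s$ with $|s|\le1$, mean zero and mean square $\bar s\ge3/4$. Compare $a_{11}=1$ with
\[
a_{11}(x)=\big(1+cn^{-1/2}s(\lambda\sqrt n\,x_1)\big)^{-1}.
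\]
For any $\lambda$, both belong to $\Sigma(1,L)$ for large $n$ if $c>0$ is small enough.

Let $U_i=\lambda\sqrt n\,X^{(1)}_{t_i}\bmod2\pi$. Under the two hypotheses this is a Markov chain with invariant density proportional to $1$ and to $1+cn^{-1/2}s$, respectively. By Lemma \ref{step}, both transition kernels converge uniformly in total variation to the wrapped normal kernel of variance $\lambda^2$. So the chains satisfy Doeblin's condition uniformly in $n$, and the solutions of their Poisson equations for $s$ converge uniformly. By the martingale central limit theorem, $n^{-1/2}\sum_is(U_i)$ converges in law to $N(0,v_\lambda)$ and to $N(c\bar s,v_\lambda)$, respectively. Here $v_\lambda$ is the asymptotic variance for the limiting chain, and $v_\lambda\to\bar s$ as $\lambda\to\infty$.

Fix $\lambda$ so that $\bar s^2/v_\lambda\ge2/3$, and then fix $c$. The Hellinger affinity $1-H^2$ cannot decrease under a kernel, and it is upper semicontinuous under weak convergence. In $\mathcal E^n$ its limit superior is thus at most
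\[
\exp\{-c^2\bar s^2/(8v_\lambda)\}\le e^{-c^2/12}.
\]

In $\mathcal G_v^n$ the log-likelihood ratio is $M-\frac12\langle M\rangle$ for a continuous martingale $M$. By (\ref{iso}) the two signals differ by at most $2^{-1/2}|\log a_{11}|$, so $\langle M\rangle\le c^2/2+o(1)$ for every design. The affinity is
\[
\E\big[e^{M/2-\langle M\rangle/8}e^{-\langle M\rangle/8}\big]\ge e^{-c^2/16}-o(1).
\]
Since $e^{-c^2/16}>e^{-c^2/12}$, no kernel can map $\mathcal G^n_v$ to $\mathcal E^n$ with vanishing error. This proves Theorem \ref{lower}(i). \qed

\subsection{Optimality of the exponent}

The upper bound in Theorem \ref{lower}(ii) is in Theorem \ref{global}. For the lower bound we use the method of many simultaneous tests, following Ray and Schmidt-Hieber \cite{RS}.

Let $k=\lfloor N\rfloor$ and $D=\lfloor n/k\rfloor$. Let $\varphi\ge0$ be a nonzero smooth function supported in $(0,1)$, and put
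\[
a_{11}(t)=1+ck^{-1/2}\sum_{j=1}^D\omega_j\varphi(nt/k-j+1),\qquad\omega\in\{0,1\}^D .
\]
These coefficients lie in $\Sigma$ for small $c$. On this subfamily $Y$ can be discarded, whatever the design. Each experiment then reduces to $D$ independent copies of a binary experiment. Let $\Lambda$ and $\Lambda'$ be the likelihood ratios of one copy in $\mathcal E^n$ and in $\mathcal G_v^n$. Expectations below are under $\omega_j=0$. For each fixed real order, the moments of both ratios are bounded for large $n$.

The second binary experiment is a Gaussian shift, so $\E(\Lambda')^{1/4}=\E(\Lambda')^{3/4}$. In the first, let $x_1,\dots,x_k\ge0$ be the logarithms of the variance ratios of the increments. Then
\[
\log\E\Lambda^\alpha=\alpha(1-\alpha)\sum_i\Big(-\frac{x_i^2}4+\frac{(1-2\alpha)x_i^3}{12}\Big)+O(k^{-1}),
\]
and $\sum x_i^3$ is of order $k^{-1/2}$. Hence $|\E\Lambda^\alpha-\E(\Lambda')^\alpha|\ge c_1k^{-1/2}$ for $\alpha=1/4$ or for $\alpha=3/4$.

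Use the identity $x^\alpha=\alpha(1-\alpha)\int_0^\infty(x\wedge y)y^{\alpha-2}dy$. By the moment bounds and $\E\Lambda=\E\Lambda'=1$, the values $y\notin[n^{-\eps},n^\eps]$ contribute negligibly to the difference. So for some $y\in[n^{-\eps},n^\eps]$,
\[
|\E(\Lambda\wedge y)-\E(\Lambda'\wedge y)|\ge c_2n^{-\eps}k^{-1/2}.
\]
Give the $\omega_j$ independent priors with $\bP(\omega_j=1)=1/(1+y)$. The Bayes errors for one coordinate are $p=\E(\Lambda\wedge y)/(1+y)$ and its analogue $p'$. They satisfy
\[
c_3n^{-\eps}\le p\le\tfrac12,\qquad|p-p'|\ge d_n:=c_3n^{-2\eps}k^{-1/2}.
\]

Take the loss to be one if more than $r=\lfloor Dp\rfloor$ coordinates are guessed wrongly, and zero otherwise. The posterior is a product measure, so the coordinatewise Bayes rule is optimal. The two Bayes risks are $\bP(\mathrm{Bin}(D,p)>r)$ and $\bP(\mathrm{Bin}(D,p')>r)$. For $|q-p|\le d_n$ we have $|r-Dq|\le C\sqrt{Dq(1-q)}$, since $D\le k$. Stirling's formula then gives
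\[
\frac d{dq}\bP(\mathrm{Bin}(D,q)>r)=D\,\bP(\mathrm{Bin}(D-1,q)=r)\ge c_4\sqrt D .
\]
The Bayes risks therefore differ by at least $c_4\sqrt D\,d_n\ge c_5n^{-2\eps}\eta$. This is a lower bound for $\Delta$, for every design and every small $\eps$. Theorem \ref{lower} is proved. \qed

\begin{thebibliography}{99}
\small
\bibitem{BRS} Bogachev, V.\,I., R\"ockner, M., Shaposhnikov, S.\,V. (2016). Distances between transition probabilities of diffusions and applications to nonlinear Fokker--Planck--Kolmogorov equations. \emph{J. Funct. Anal.} 271, 1262--1300.
\bibitem{Bo} Bonis, T. (2020). Stein's method for normal approximation in Wasserstein distances with application to the multivariate central limit theorem. \emph{Probab. Theory Related Fields} 178, 827--860.
\bibitem{BL} Brown, L.\,D., Low, M.\,G. (1996). Asymptotic equivalence of nonparametric regression and white noise. \emph{Ann. Statist.} 24, 2384--2398.
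\bibitem{CDG} Cl\'ement, E., Delattre, S., Gloter, A. (2013). An infinite dimensional convolution theorem with applications to the efficient estimation of the integrated volatility. \emph{Stochastic Process. Appl.} 123, 2500--2521.
\bibitem{DR} Dalalyan, A., Rei\ss, M. (2007). Asymptotic statistical equivalence for ergodic diffusions: the multidimensional case. \emph{Probab. Theory Related Fields} 137, 25--47.
\bibitem{Da} Davie, A.\,M. (2014). KMT theory applied to approximations of SDE. In \emph{Stochastic Analysis and Applications 2014}, Springer, 185--201.
\bibitem{DH} Delattre, S., Hoffmann, M. (2002). Asymptotic equivalence for a null recurrent diffusion. \emph{Bernoulli} 8, 139--174.
\bibitem{Do} Dohnal, G. (1987). On estimating the diffusion coefficient. \emph{J. Appl. Probab.} 24, 105--114.
\bibitem{FL} Flint, G., Lyons, T. (2015). Pathwise approximation of SDEs by coupling piecewise abelian rough paths. arXiv:1505.01298.
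\bibitem{FZ} Florens-Zmirou, D. (1993). On estimating the diffusion coefficient from discrete observations. \emph{J. Appl. Probab.} 30, 790--804.
\bibitem{GL} Genon-Catalot, V., Lar\'edo, C. (2014). Asymptotic equivalence of nonparametric diffusion and Euler scheme experiments. \emph{Ann. Statist.} 42, 1145--1165.
\bibitem{GLP} Genon-Catalot, V., Lar\'edo, C., Picard, D. (1992). Non-parametric estimation of the diffusion coefficient by wavelets methods. \emph{Scand. J. Statist.} 19, 317--335.
\bibitem{Go} Gobet, E. (2001). Local asymptotic mixed normality property for elliptic diffusion: a Malliavin calculus approach. \emph{Bernoulli} 7, 899--912.
\bibitem{GN} Grama, I., Nussbaum, M. (1998). Asymptotic equivalence for nonparametric generalized linear models. \emph{Probab. Theory Related Fields} 111, 167--214. arXiv:2412.15057.
\bibitem{HMS} Hairer, M., Mattingly, J.\,C., Scheutzow, M. (2011). Asymptotic coupling and a general form of Harris' theorem with applications to stochastic delay equations. \emph{Probab. Theory Related Fields} 149, 223--259.
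\bibitem{JS} Jacod, J., Shiryaev, A.\,N. (2003). \emph{Limit Theorems for Stochastic Processes}, 2nd ed. Springer.
\bibitem{KMT} Koml\'os, J., Major, P., Tusn\'ady, G. (1975). An approximation of partial sums of independent RV's and the sample DF. I. \emph{Z. Wahrsch. Verw. Gebiete} 32, 111--131.
\bibitem{Ma} Mammen, E. (1986). The statistical information contained in additional observations. \emph{Ann. Statist.} 14, 665--678.
\bibitem{MN} Milstein, G., Nussbaum, M. (1998). Diffusion approximation for nonparametric autoregression. \emph{Probab. Theory Related Fields} 112, 535--543.
\bibitem{MZ} Mykland, P.\,A., Zhang, L. (2009). Inference for continuous semimartingales observed at high frequency. \emph{Econometrica} 77, 1403--1445.
\bibitem{Na} Nash, J. (1956). The imbedding problem for Riemannian manifolds. \emph{Ann. of Math.} 63, 20--63.
\bibitem{NF} Nelson, D.\,B., Foster, D.\,P. (1994). Asymptotic filtering theory for univariate ARCH models. \emph{Econometrica} 62, 1--41.
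\bibitem{Nu} Nussbaum, M. (1996). Asymptotic equivalence of density estimation and Gaussian white noise. \emph{Ann. Statist.} 24, 2399--2430.
\bibitem{RS} Ray, K., Schmidt-Hieber, J. (2018). The Le Cam distance between density estimation, Poisson processes and Gaussian white noise. \emph{Math. Stat. Learn.} 1, 101--170.
\bibitem{Re} Rei\ss, M. (2011). Asymptotic equivalence for inference on the volatility from noisy observations. \emph{Ann. Statist.} 39, 772--802.
\bibitem{Tr} Trevisan, D. (2016). Well-posedness of multidimensional diffusion processes with weakly differentiable coefficients. \emph{Electron. J. Probab.} 21, paper 22.
\end{thebibliography}

\end{document}
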